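# Makanin–Razborov diagrams for all relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belegradek and Szczepański showed that a finitely generated group with infinitely many conjugacy classes of non-parabolic homomorphisms to a relatively hyperbolic group $G$ acts non-trivially on an $\mathbb R$-tree. We describe the whole set of homomorphisms. For every finitely presented $H$, a finite Makanin–Razborov diagram parametrizes $\mathrm{Hom}(H,G)$ in terms of homomorphisms to the peripheral subgroups. These subgroups are arbitrary, and torsion is allowed. Finite presentability of $H$ cannot be dropped. For finitely generated $H$ we prove a relative finite presentation theorem for limit groups, and we sharpen both parts of the Belegradek–Szczepański theorem. The method applies to all acylindrical actions on hyperbolic spaces.

## 1. Introduction

Let $G$ be hyperbolic relative to a finite collection $\mathcal P$ of subgroups. A subgroup is *parabolic* if it is conjugate into a member of $\mathcal P$. It is *elementary* if it is parabolic or virtually cyclic; finite groups count as virtually cyclic. We write f.g. for finitely generated and f.p. for finitely presented.

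The main theorem of [BS] says that a f.g. group $H$ with infinitely many pairwise non-conjugate, non-parabolic homomorphisms to $G$ acts non-trivially on an $\mathbb R$-tree. If the homomorphisms are injective, then each f.g. subgroup of an arc stabilizer is isomorphic to an elementary subgroup of $G$.

### Previous results

For arbitrary $\mathcal P$, Druţu and Sapir [DS] replaced the $\mathbb R$-tree by a simplicial tree and obtained splitting theorems in the injective case. Dahmani proved finiteness, up to conjugacy, of the images of a f.p. group under homomorphisms without accidental parabolics [D1]. For torsion-free $G$ he also reduced the solvability of equations to the peripheral subgroups [D2]. These statements do not describe $\mathrm{Hom}(H,G)$ when it contains infinitely many conjugacy classes.

Such a description, a Makanin–Razborov diagram, is known for the following targets:

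- free groups [Ra, KM, S1] and hyperbolic groups [S2, WR];
- limit groups [Al], and torsion-free groups hyperbolic relative to free abelian subgroups [Gr];
- free products, for f.p. $H$, by Jaligot and Sela [JS].

Jaligot and Sela expected extensions to acylindrical splittings and to classes of relatively hyperbolic groups. Groves and Hull [GH] developed the shortening argument for acylindrical actions and proved that equational noetherianity passes from $\mathcal P$ to $G$. They also announced diagrams, modulo non-divergent homomorphisms, for equationally noetherian targets.

We construct diagrams with no hypothesis on $\mathcal P$.

### New results

A *resolution* of $H$ is a chain of epimorphisms of f.p. groups
$$H\xrightarrow{\pi_0}H_0\xrightarrow{\pi_1}\cdots\xrightarrow{\pi_m}H_m,$$
together with f.g. subgroups $M_i\le\mathrm{Aut}(H_i)$ for $i<m$. A homomorphism $\sigma$ defined on $H_m$ *yields* the homomorphisms
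$$\sigma\,\pi_m\,\alpha_{m-1}\,\pi_{m-1}\cdots\alpha_0\,\pi_0\qquad(\alpha_i\in M_i).$$

A *peripheral datum* on a group $\Lambda$ is a decomposition of $\Lambda$ as a finite graph of f.g. groups with two kinds of vertices. A *rigid* vertex $v$ is labelled by a homomorphism $\sigma_v:\Lambda_v\to G$. A *parabolic* vertex $v$ is labelled by some $P_v\in\mathcal P$. Every edge with infinite group must join a rigid vertex to a parabolic one. A homomorphism $\Lambda\to G$ is *standard* if it is conjugate to $\sigma_v$ on each rigid $\Lambda_v$, and maps each parabolic $\Lambda_v$ into a conjugate of $P_v$.

**Theorem A.** *Let $G$ be any relatively hyperbolic group and $H$ a f.p. group. There are finitely many resolutions of $H$, each with a peripheral datum on its last group, such that $\mathrm{Hom}(H,G)$ is exactly the set of homomorphisms yielded by the standard homomorphisms.*

*Moreover, there are a f.g. subgroup $M\le \mathrm{Aut}(H)$ and finitely many peripheral data on $H$ itself such that every embedding $H\to G$ has the form $\sigma\alpha$, with $\sigma$ standard and $\alpha\in M$.*

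A standard homomorphism is specified by homomorphisms $\Lambda_v\to P_v$ and one conjugating element for each edge. If the edge group has infinite image, almost malnormality confines this element to one coset of $P_v$. Otherwise it ranges over a coset of the centralizer of a finite subgroup. Apart from these centralizers, the remaining parameters are therefore solutions of equations in the peripheral subgroups.

A set $\mathcal G$ of isometric actions $(G,X)$ is *uniformly acylindrical* if there are a constant $\delta$ and functions $R,N$ with the following property. Each $X$ is geodesic and $\delta$-hyperbolic, and whenever $d(x,y)\ge R(\varepsilon)$, at most $N(\varepsilon)$ elements of $G$ move both $x$ and $y$ by at most $\varepsilon$. For a homomorphism $\rho$ to a member of $\mathcal G$, and a finite subset $\Sigma$ of its domain, put
$$|\rho|_\Sigma=\inf_{x\in X}\sum_{s\in\Sigma}d(x,\rho(s)x).$$

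**Theorem B.** *Let $\mathcal G$ be uniformly acylindrical and $H$ f.p. There are a constant $D$ and finitely many resolutions of $H$ with the following properties. The last group of each resolution splits over finite groups, with vertex groups generated by finite sets $\Sigma_v$. Every homomorphism from $H$ to a member of $\mathcal G$ is yielded by some $\sigma$ satisfying $|\sigma|_{\Sigma_v}\le D$ for all $v$.*

The next two results need only finite generation. Limit groups, and their loxodromic elements and bounded subgroups, are defined in §2.

**Theorem C.** *Let $L$ be a limit group over a uniformly acylindrical family.*

1. *The centralizer of each loxodromic element of $L$ is f.g. and virtually abelian.*
2. *Each f.g. subgroup of $L$ is f.p. relative to finitely many bounded subgroups.*

Part 2 immediately implies [GH, Theorem B], which reduces equational noetherianity to non-divergent sequences.

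**Corollary D.** *Let $H$ be f.g., and let $\rho_k:H\to G$ be a sequence of pairwise non-conjugate, non-parabolic homomorphisms to a relatively hyperbolic group. Every limit group of the sequence splits non-trivially over a subgroup that is f.g. virtually abelian or embeds in a member of $\mathcal P$. If the $\rho_k$ are injective, then $H$ splits non-trivially over a subgroup isomorphic to an elementary subgroup of $G$.*

Compared with [BS], the tree is simplicial and stabilizers in the limit group are controlled without injectivity. The conclusion also concerns whole edge groups, rather than their f.g. subgroups.

In §8 we show that the first assertion of Theorem A fails for some f.g. group $H$, even when $G$ is a free product. Our diagrams are not canonical, and the proof is not effective.

### Method and credit

The shortening moves of §5 are those of Rips and Sela [RS], adapted in [WR, GH]. The diagonal argument of §6 follows Sela [S2] and [JS, Theorem 13], where the free product prototype of Theorem C is developed.

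We replace the JSJ decomposition by a compactness argument that selects finitely many shortening automorphisms. We then lift these simultaneously to f.p. covers (§4). An order on ultrafilters that preserves all bounded subgroups removes the need for equational noetherianity. Finally, Lemma 7.1 identifies the bounded limit groups over $G$.

## 2. Limit groups

Fix a uniformly acylindrical family $\mathcal G$. We use two standard facts; see [Bo, Lemma 2.2], [DGO, Lemma 6.5] and [GH, §2].

- **(F1)** Every element is loxodromic or has bounded orbits. Stable translation lengths of loxodromic elements have a uniform positive lower bound. An element with bounded orbits moves some point by at most a constant depending on $\delta$.
- **(F2)** For loxodromic $g$, the stabilizer $E(g)$ of its pair of fixed points at infinity is virtually cyclic. The finite subgroups of $E(g)$ have uniformly bounded order.

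Let $E^+(g)$ be the subgroup fixing both points. It is an extension of a finite group of bounded order by $\mathbb Z$. Hence there is a uniform $\nu\ge1$ such that the centre of $E^+(g)$ has index at most $\nu$ and contains $g^\nu$, and every element of $E(g)\setminus E^+(g)$ inverts $g^\nu$.

Fix a f.g. free group $F$. Let $\Omega$ be the set of homomorphisms from $F$ to members of $\mathcal G$, and let $\beta\Omega$ be the compact space of ultrafilters on $\Omega$. Given $\omega\in\beta\Omega$, "a.e." means on a set belonging to $\omega$. Put
$$N_\omega=\{f\in F:\rho(f)=1\text{ a.e.}\},\qquad L_\omega=F/N_\omega .$$
The *limit group* $L=L_\omega$ is a subgroup of the ultraproduct of the targets. For $g\in L$, the element $\rho(g)$ is thus well defined up to changes on a null set. The limit groups of a sequence of homomorphisms from a quotient $H$ of $F$ are those given by non-principal ultrafilters on the sequence.

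An element $g\in L$ is *loxodromic* if $\rho(g)$ is loxodromic a.e. For finite $\Sigma\subset F$ put $|\omega|_\Sigma=\lim_\omega|\rho|_\Sigma$. The subgroup of $L$ generated by the image of $\Sigma$ is *bounded* if $|\omega|_\Sigma<\infty$. This depends only on the subgroup. Conjugates and f.g. subgroups of bounded subgroups are bounded. By (F1), each non-loxodromic element generates a bounded subgroup.

For loxodromic $g\in L$ put
$$A(g)=\{h\in L:hg^\nu h^{-1}=g^{\pm\nu}\}=\{h\in L:\rho(h)\in E(\rho(g))\text{ a.e.}\}.\tag{1}$$
Let $A^+(g)$ be the centralizer of $g^\nu$, and let $\mathcal A=\mathcal A_\omega$ be the set of all the groups $A(g)$. Passing (F2) to the ultraproduct gives the following.

- $A^+(g)$ has index at most 2 in $A(g)$. It has finitely many torsion elements, and its centre has finite index.
- Each $h\in A(g)$ of infinite order is loxodromic, with $A(h)=A(g)$ and $A^+(h)=A^+(g)$.
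- Distinct members of $\mathcal A$ have finite intersection, and each is almost malnormal in $L$.

An *approximation* of $L=F/N$ is a group $F/N'$, where $N'\le N$ is the normal closure of a finite set. *Arbitrarily deep* means that $N'$ can be chosen to contain any given finite subset of $N$. Almost every $\rho$ factors through any given approximation of $L_\omega$. If $L$ is the direct limit of a sequence of epimorphisms of f.p. groups, then the late terms are arbitrarily deep approximations: lift a basis of $F$ to the first term.

## 3. Splittings

Trees are simplicial, with actions without inversions, unless they are called $\mathbb R$-trees. A subgroup is *elliptic* if it fixes a point. A splitting is *relative to* the subgroups that are elliptic in it. A f.g. group acts cocompactly on some invariant subtree of any tree. If the edge groups of that subtree are f.g., so are its vertex groups.

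An automorphism *is a conjugation on* a subgroup if it agrees there with an inner automorphism. We use two standard constructions.

**Blow-up** [GL, Proposition 2.2]. Suppose the edge stabilizers of a tree $S$ are elliptic in a tree $S'$. We can equivariantly replace each vertex $v$ of $S$ by a subtree of $S'$ invariant under its stabilizer, choosing a point when possible. Old edges keep their stabilizers, and stabilizers of new edges fix edges of the chosen subtrees. A subgroup is elliptic in the result exactly when it is elliptic in both $S$ and $S'$. Similarly, a vertex can be blown up using any splitting of its group relative to the incident edge groups.

**Natural extension.** Let $\varphi$ be an automorphism of a vertex group $\Gamma_v$ in a graph of groups. Suppose that, for each oriented edge $e$ leaving $v$, it is conjugation by $c_e\in\Gamma_v$ on the group of $e$. Put $c_e=1$ for the other oriented edges. Then $\varphi$, the identity on the other vertex groups, and $e\mapsto c_e\,e\,c_{\bar e}^{-1}$ define an automorphism of the fundamental group.

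**Lemma 3.1.** *Let $L$ be f.g., let $C\ge1$, and let $\mathcal K$ be a conjugation-invariant family of subgroups. Then $L$ has a splitting relative to $\mathcal K$, possibly trivial, with edge groups of order at most $C$ and the following property. Each vertex group $V$ contains finitely many members of $\mathcal K$ relative to which it has no non-trivial splitting over a subgroup of order at most $C$.*

*Proof.* Consider minimal $L$-trees $S$ with edge stabilizers of order at most $C$. Let $\mathrm{Ell}(S)$ be the set of elliptic subgroups. By blowing up, the family of these sets is closed under finite intersections.

By Linnell accessibility ([Li], [We, Theorem 1]), such trees have a bounded number of edge orbits once subdivision vertices are erased. Given a chain $\mathrm{Ell}(S_1)\subsetneq\dots\subsetneq\mathrm{Ell}(S_k)$, blow up $S_k$ using $S_{k-1}$, then using $S_{k-2}$, and so on, taking minimal subtrees. Each step increases that number of orbits. So strict chains have bounded length.

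For each finite $\mathcal K_0\subset\mathcal K$ there is therefore a least set $\mathrm{Ell}(S)$ containing $\mathcal K_0$, and it increases with $\mathcal K_0$. Choose $\mathcal K_0$ making it maximal. Then it contains $\mathcal K$.

An infinite elliptic subgroup fixes a unique vertex. So the infinite conjugates of members of $\mathcal K_0$ inside a vertex group $V$ form finitely many $V$-conjugacy classes. A non-trivial splitting of $V$ relative to these, over a subgroup of order at most $C$, would give a blow-up contradicting the minimality of $\mathrm{Ell}(S)$. ∎

Let $\Gamma$ be a finite graph of groups, with an orientation chosen on each edge. Its *path group* $\Pi$ is the multiple HNN extension of the free product of the vertex groups, with one stable letter $t_e$ for each edge. It is the free product of $\pi_1\Gamma$ and a f.g. free group. The next lemma is a form of the usual approximation by folds (compare [WR]).

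**Lemma 3.2.** *Suppose $\pi_1\Gamma$ is f.g.*

*(a) $\Pi$ is the direct limit of epimorphisms $\Pi^1\to\Pi^2\to\cdots$ given by increasing finite presentations of the following form. The generators are the $t_e$ and finite sets $Y_v^n\subset\Gamma_v$, with $\bigcup_n\langle Y_v^n\rangle=\Gamma_v$. Each relation is either a relation of some $\Gamma_v$, or an edge relation $t_eut_e^{-1}=u'$, where $u,u'$ represent the same element of the edge group at its two ends. If $\Gamma_v$ is virtually abelian, the relations at $v$ present $\langle Y_v^n\rangle$.*

*(b) The group $\pi_1\Gamma$ has arbitrarily deep approximations that split over the same graph, with f.g. vertex and edge groups mapping into those of $\Gamma$. Finite edge groups are unchanged.*

*Proof.* Choose finite sets $Y_v^1$ which generate $\Pi$ together with the $t_e$. Include each finite edge group at both ends, with its multiplication table and edge relations. Add no further edge relations for these edges.

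Now repeatedly do one of two things. Either add a vertex relation, or take a word in the current generators that represents an element of an edge group and add its edge relation. In the second case, introduce a new generator at the other end if necessary. Each step is an epimorphism. Arrange that every possible step is eventually taken. Since f.g. virtually abelian groups are f.p., we can also complete their presentations after each step.

Put $U_v=\bigcup_n\langle Y^n_v\rangle$. An element of an edge group lies in the group $U_v$ at one end exactly when it does at the other. Write $g\in\Gamma_v$ as a word in the $t_e$ and the groups $U_w$. Britton reductions preserve this form and eventually remove all stable letters. Hence $g\in U_v$, which proves (a).

For (b), kill the $t_e$ on a maximal tree. As vertex and edge groups of the resulting group take the subgroups generated by $Y_v^n$ and by the words $u$ in the edge relations. The presentation shows that it is the fundamental group of this graph of groups. ∎

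## 4. Lifting automorphisms

Let $L=L_\omega=F/N$. Call $\alpha\in\mathrm{Aut}(L)$ *modular* if there is a cocompact $L$-tree $S_\alpha$ with two properties.

- **(M1)** Each edge stabilizer is virtually cyclic or lies in a member of $\mathcal A$.
- **(M2)** Each vertex stabilizer $W$ is of one of three types:
  - (a) $\alpha$ is a conjugation on $W$;
  - (b) $W$ maps with finite kernel onto the fundamental group of a compact hyperbolic 2-orbifold;
  - (c) $W$ lies in a member of $\mathcal A$, and $\alpha$ is a conjugation on some $W_0\trianglelefteq W$ with $W/W_0$ f.g.

Inverses of modular automorphisms are modular. In a group of type (b), f.g. subgroups are f.p. and virtually abelian subgroups are f.g. For each $\alpha\in\mathrm{Aut}(L)$, fix an endomorphism $\hat\alpha$ of $F$ lifting it.

**Proposition 4.1.** *Let $\alpha_1,\dots,\alpha_k$ be modular. There are arbitrarily deep approximations $F/N'$ of $L$ with $\hat\alpha_i(N')\subset N'$ for all $i$.*

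The trees $S_{\alpha_i}$ need not be compatible. We also do not yet know that the members of $\mathcal A$ are f.g. Let $\mathcal B\subset\mathcal A$ consist of those that are not.

For $B=A(g)\in\mathcal B$, let $Z$ be the centre of $A^+(g)$. Call $B_0\le B$ *large* if $Z/(Z\cap B_0)$ is f.g. Finite intersections of large subgroups are large. If $B_0$ is large, then $B=DB_0$ for some f.g. subgroup $D$, so $B_0$ is not f.g.

**Lemma 4.2.** *Let $S$ be a cocompact $L$-tree satisfying (M1).*

1. *Each $B\in\mathcal B$ fixes a vertex or preserves a line of $S$.*
2. *There is a tree $S^c$ satisfying (M1) in which all members of $\mathcal B$ are elliptic. Each of its vertex stabilizers is a vertex stabilizer of $S$ or a member of $\mathcal B$. Each edge whose stabilizer is not f.g. has an endpoint whose stabilizer is a member of $\mathcal B$.*
3. *A modular automorphism is a conjugation on a large subgroup of each $B\in\mathcal B$.*

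*Proof.* By (M1) and almost malnormality, an edge stabilizer that meets $B$ in an infinite group lies in $B$.

(1) If $B$ contains an element $h$ hyperbolic on $S$, then $B$ normalizes $\langle h^\nu\rangle$ and preserves its axis. Otherwise write $B=A(g)$ and consider the non-empty $B$-invariant subtree $\mathrm{Fix}(g^\nu)$. If it were unbounded, it would contain two coherently oriented edges in the same orbit. An element taking one to the other is hyperbolic, and lies in $B$ by almost malnormality. So the subtree is bounded, and $B$ fixes a vertex.

(2) Let $Y_B$ be the union of the edges whose stabilizer is an infinite subgroup of $B$. The stabilizer of such an edge fixes the path from it to the vertex or line given by (1). An invariant line lies in $Y_B$, because the kernel of the action of $B$ on it is infinite. So $Y_B$ is connected.

If $Y_B$ is non-empty, its stabilizer is $B$. Distinct $Y_B$ share no edge. As in the tree of cylinders [GL], replace the edges of each non-empty $Y_B$ by the cone on its vertex set. The resulting tree is $S^c$.

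(3) By (1) applied to $S_\alpha$, some $B_1\trianglelefteq B$ with $B/B_1$ f.g. lies in a vertex stabilizer $W$. Since $B_1$ is not f.g., $W$ is of type (a) or (c). Take $B_1$ or $B_1\cap W_0$ respectively. ∎

*Proof of Proposition 4.1.* Put $S_i=(S_{\alpha_i})^c$.

**Step 1: edges whose groups are not f.g.** Let $S_i'$ be obtained from $S_i$ by collapsing the edges with f.g. stabilizer. The remaining edge stabilizers lie in members of $\mathcal B$, so they are elliptic in every $S_j'$. Blow up $S_1'$ successively using $S_2',\dots,S_k'$, pass to a cocompact subtree, and apply Lemma 4.2(2).

This gives a splitting of $L$ whose vertex groups are elliptic in all the $S_i'$. Each edge whose group is not f.g. is incident to a *$\mathcal B$-vertex*, meaning a vertex whose group is a member of $\mathcal B$.

**Step 2: the other edges.** We modify this graph of groups $\Gamma$. Throughout, $\pi_1\Gamma$ stays f.g. and has an epimorphism to $L$ that is injective on vertex groups and has finitely normally generated kernel. We identify vertex groups with their images in $L$.

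To *unglue* is to replace every f.g. edge group by the trivial group. This adds finitely many normal generators to the kernel. It also preserves finite generation: the components of the complement of these edges carry the vertex groups of a splitting of a f.g. group over f.g. subgroups.

For $i=1,\dots,k$ in turn, unglue and then blow up using $S_i$. The blow-up is possible because all non-trivial edge groups lie in members of $\mathcal B$. Each vertex group is elliptic in $S_i'$, so it preserves a subtree of $S_i$ with f.g. virtually abelian edge stabilizers. Using these subtrees makes the new edge groups f.g. The $\mathcal B$-vertices are not blown up. After each blow-up pass to a cocompact subtree, and at the end unglue once more.

Now all vertex groups are elliptic in all the $S_i$. Every non-trivial edge group fails to be f.g. and is incident to a $\mathcal B$-vertex.

Suppose such an edge joins a $\mathcal B$-vertex with group $B$ to a vertex whose group lies in a member of $\mathcal B$. Distinct members of $\mathcal B$ have finite intersection and $B$ is almost malnormal. So the amalgam or HNN extension carried by this edge maps onto $B$. Replace the edge and its ends by one vertex with group $B$. This replaces $\pi_1\Gamma$ by a quotient through which the map to $L$ factors. Repeat while possible.

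Consider a vertex group $U$ that is not a $\mathcal B$-vertex group. If it has a non-trivial incident edge, then it lies in no member of $\mathcal B$, and it has a virtually abelian subgroup that is not f.g. Hence it lies in a type (a) stabilizer of every $S_{\alpha_i}$.

If instead all incident edge groups are trivial, then $U$ is a free factor, so it is f.g. By (M2), either every $\alpha_i$ is a conjugation on $U$, or $U$ is f.p. In the latter case replace $U$ by a f.g. free group mapping onto it, written as a rose of trivial groups.

We have reached the following situation. Each vertex is either a $\mathcal B$-vertex or is *fixed*, meaning that every $\alpha_i$ is a conjugation on its group. Each edge with non-trivial group has infinite group and runs from a $\mathcal B$-vertex to a fixed vertex.

**Step 3: the lifts.** Write $L=\Pi/\langle\!\langle\mathcal R\rangle\!\rangle$, where $\Pi$ is the path group and $\mathcal R$ is finite. Take the groups $\Pi^n$ of Lemma 3.2(a), and lift $\mathcal R$ to $\Pi^1$. For $g\in L$ fix a preimage $\tilde g\in\Pi^1$.

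Let $\alpha=\alpha_i$. On $\Gamma_v$ write $\alpha(x)=g_v\beta_v(x)g_v^{-1}$. If $v$ is fixed, take $\beta_v=\mathrm{id}$. If $\Gamma_v=B\in\mathcal B$, choose $g_v$ so that $\beta_v$ is the identity on a large subgroup $B_0$. This subgroup contains a loxodromic element, so $\beta_v(B)=B$ by formula (1). Write $B=DB_0$ with $D$ f.g. Then $\beta_v$ maps every subgroup of $B$ containing $D$ and $\beta_v(D)$ into itself. In particular it maps $\langle Y_v^n\rangle$ into itself for large $n$.

For an edge $e$ with non-trivial group, running from $v$ to $w$, put
$$z_e=t_e^{-1}g_w^{-1}\alpha(t_e)g_v\in L.$$
Applying $\alpha$ to the edge relations gives
$$z_e\,\beta_v(u)\,z_e^{-1}=u\qquad(u\in\Gamma_e\le\Gamma_v).\tag{2}$$
Almost malnormality gives $z_e\in\Gamma_v$. So $z_e\in\langle Y_v^n\rangle$ for large $n$.

Define $\tilde\alpha$ on the generators of $\Pi^n$ by
$$x\mapsto\tilde g_v\,\beta_v(x)\,\tilde g_v^{-1}\quad(x\in Y_v^n),\qquad t_e\mapsto\tilde g_w\,t_e\,z_e\,\tilde g_v^{-1}.$$
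For an edge with trivial group, send $t_e$ to the chosen preimage of $\alpha(t_e)$ instead. The vertex relations are preserved. The edge relations are preserved by (2), which holds in $\Pi^n$ because the relations at $v$ present $\langle Y_v^n\rangle$.

So we have compatible endomorphisms of the $\Pi^n$, for large $n$, lifting $\alpha$. Since $\mathcal R$ is finite, they descend to $\Pi^n/\langle\!\langle\mathcal R\rangle\!\rangle$ for large $n$. These groups are arbitrarily deep approximations of $L$. For large $n$, each $\tilde\alpha_i$ agrees in them with $\hat\alpha_i$ on a basis of $F$. The kernel of the map from $F$ is then $\hat\alpha_i$-invariant. ∎

## 5. Shortening

### The limit tree

Let $V\le L=L_\omega$ be generated by the image of a finite set $\Sigma\subset F$, and suppose $V$ is not bounded. Put $\lambda=\lambda_\rho=|\rho|_\Sigma$. Base each space at a point realizing this infimum to within 1, and divide its metric by $\lambda$. The ultralimit is an $\mathbb R$-tree $\mathcal T$. Every element of the ultraproduct that moves the base points by $O(\lambda)$ acts on $\mathcal T$.

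The function $\sum_{s\in\Sigma}d(x,sx)$ has minimum 1 on $\mathcal T$. So $V$ has no fixed point, and it has a minimal subtree $T$. The minimum is attained at some $o\in T$. Indeed, projecting to a finite subtree of $T$ that meets the axis or fixed set of each $s\in\Sigma$ increases no term of the sum.

Elements of a bounded subgroup of $V$ have translation length zero. By Serre's lemma, bounded subgroups are therefore elliptic in $T$.

Stabilizers of arcs and tripods are pointwise stabilizers. An arc is *unstable* if some subarc has a larger stabilizer. Parts (a)–(c) of the next lemma follow Paulin's argument; compare [BS, GH].

**Lemma 5.1.** *There is a constant $C$, depending only on $\mathcal G$, with the following properties.*

*(a) An arc stabilizer with more than $C$ elements contains a loxodromic element. It lies in $A^+(g)$ for every loxodromic $g$ that it contains.*

*(b) Stabilizers of tripods and of unstable arcs have order at most $C$.*

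*(c) Suppose $Q^+\le V$ acts on a line by translations and $g\in Q^+$ acts non-trivially. Then $g$ is loxodromic and $Q^+\le A^+(g)$.*

*(d) Suppose a loxodromic element $c$ fixes an arc $[a,b]$. Then there are integers $m_\rho$ such that $z=(\rho(c)^{m_\rho})$ acts on $\mathcal T$ and $d(a,zb)<d(a,b)$.*

*Proof.* Hyperbolicity gives constants $\kappa,\kappa'>0$, depending only on $\delta$, with three standard properties.

- If an isometry $g$ moves both ends of a long geodesic $\gamma:[-\ell,\ell]\to X$ by at most $r\le\ell/100$, then there is $\tau(g)$, with $|\tau(g)|\le r+\kappa$, such that $d(g\gamma(t),\gamma(t+\tau(g)))\le\kappa$ for $|t|\le\ell/2$.
- The stable translation length of $g$ is at least $d(x,g^2x)-d(x,gx)-\kappa$, for every $x$.
- Each side of a geodesic triangle has a point within $\kappa$ of the other two sides. The points within $2\kappa$ of all three sides form a set of diameter at most $\kappa'$.

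Put $\Theta=100\kappa+\kappa'$ and $C=N(\Theta+\kappa)$.

Approximate an arc $I$ by geodesics $\gamma=\gamma_\rho$. Say that $g$ *nearly fixes* $I$ if it moves each end by less than $|I|/1000$. Then $\tau(g)$ is defined a.e. Call $g$ *slow* if $|\tau(g)|\le\Theta$ a.e. Acylindricity at the points $\gamma(\pm\ell/4)$ shows that at most $C$ elements are slow. An element that is not slow has stable translation length at least $|\tau(g)|-4\kappa\ge0.9|\tau(g)|$ a.e., so it is loxodromic.

A commutator of two elements nearly fixing $I$ moves $\gamma(\pm\ell/4)$ by at most $4\kappa$. So there are at most $C$ such commutators. Suppose $g$ is loxodromic and $h,g,\dots,g^C$ nearly fix $I$. Two of the commutators $[g^i,h]$, $0\le i\le C$, coincide. Thus $h$ commutes with a non-trivial power of $g$, and $h\in A^+(g)$. This proves (a). Taking $I$ to be a long segment of the line proves (c).

Let $g$ fix a tripod, which we may assume has equal legs. Approximate the tripod by triangles, and let $x$ be a point of one side within $\kappa$ of the other two. By the first property above, $gx$ is within $2\kappa$ of all three sides. Hence $d(x,gx)\le\kappa'$, and $g$ is slow. This bounds tripod stabilizers.

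Now let $J\subset I$ be arcs, and suppose the stabilizer of $I$ has more than $C$ elements. It contains a loxodromic $g$, and by (a) the stabilizer of $J$ centralizes $g^\nu$. The subtree $\mathrm{Fix}(g^\nu)$ contains $I$ and contains no tripod. The stabilizer of $J$ preserves this interval and fixes $J$, so it fixes $I$. This proves (b).

For (d), put $I=[a,b]$ and replace $c$ by a power that is not slow. Then $\Theta<|\tau(c)|=o(\lambda)$. Put $\theta=|I|/100$ and $m_\rho=\lfloor\theta\lambda/|\tau(c)|\rfloor$. The element $z$ moves the limits of $\gamma(\pm\ell/4)$ by at most $1.01\theta$, and its translation length is at least $0.9\theta$. Its axis therefore contains the $2\theta$-neighbourhood in $I$ of the midpoint $p$. Changing the signs of the $m_\rho$ if necessary, we have $zp\in[a,p)$. Then
$$d(a,zb)\le d(a,zp)+d(p,b)<d(a,b).\qquad∎$$

### The components

Assume in addition that $V$ has no non-trivial splitting over a subgroup of order at most $C$ relative to some finite set of bounded subgroups.

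We apply Guirardel's structure theorem in its relative form [Gu, Theorem 5.1]. Its hypotheses are the ascending chain condition on arc stabilizers, and that stabilizers of unstable arcs are f.g. and not properly contained in a conjugate of themselves. These follow from Lemma 5.1(b). The theorem gives either a relative splitting over the stabilizer of a tripod or an unstable arc, which we have excluded, or the following decomposition.

The tree $T$ is covered by an invariant family of closed non-degenerate subtrees, its *components*. Two components meet in at most one point, and each arc is covered by finitely many of them. Let $Y$ be a component, $Q$ its stabilizer, and $Q_0$ the kernel of the action of $Q$ on $Y$. One of the following holds.

- *Simplicial:* the action on $Y$ is simplicial.
- *Axial:* $Y$ is a line, and $Q/Q_0$ is f.g. with dense orbits.
- *Seifert:* $Y$ is not a line, and the action of $Q/Q_0$ is dual to an arational measured foliation on a compact 2-orbifold $O$. Such an action has dense orbits and trivial arc stabilizers. Its point stabilizers are finite groups or (virtually cyclic) boundary subgroups.

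The *skeleton* is the bipartite tree whose vertices are the components and the points lying in at least two components. It is a minimal $V$-tree [Gu, §1].

**Lemma 5.2.** *If $Y$ is Seifert, then $Q_0$ is finite. If $Y$ is axial, then $Q$ lies in a member of $\mathcal A$. In both cases there are $\varphi_k\in\mathrm{Aut}(Q)$ and $y_k\in Y$ such that:*

1. *$d(y_k,\varphi_k(q)y_k)\to0$ for each $q\in Q$;*
2. *for each $p\in Y$, the map $\varphi_k$ is conjugation by some $c_{p,k}\in Q$ on $\mathrm{Stab}_Q(p)$, with $d(y_k,c_{p,k}\,p)\to0$.*

*Proof.* We first obtain (1) with each $\varphi_k$ a conjugation on all point stabilizers. Note that if (1) holds for a sequence in some group of automorphisms, then it holds for a sequence in any finite-index subgroup. Indeed, pass to a subsequence in one right coset and replace $\varphi_k$ by $\varphi_k\varphi_1^{-1}$.

*Seifert case.* The group $Q_0$ fixes a tripod, so it is finite. Property (1) holds for $Q/Q_0$, with automorphisms induced by homeomorphisms of $O$ [RS, Proposition 5.2; WR]. We recall why.

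Pass to a finite regular surface cover, with deck group $\Phi$, and take a short transverse arc $J$. Cut along $\Phi J$, along the saddle connections, and along the leaf segments issuing from singularities and from the ends of $\Phi J$, each stopped when it first meets $\Phi J$. This gives a $\Phi$-invariant cell decomposition with boundedly many cells, whose edges have transverse measure at most that of $J$. As $J$ shrinks, one equivariant combinatorial type occurs infinitely often. The equivariant homeomorphisms carrying the first decomposition of this type to the later ones induce the required automorphisms.

The f.p. group $Q/Q_0$ has only finitely many classes of extensions with kernel $Q_0$. So a finite-index subgroup of the automorphisms induced by homeomorphisms lifts to $Q$. The lifts permute the finitely many conjugacy classes of finite subgroups and boundary subgroups of $Q$. Each of these subgroups has finite outer automorphism group. Hence a finite-index subgroup of the lifts acts by a conjugation on each of them.

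*Axial case.* Identify $Y$ with $\mathbb R$, so that $0$ is fixed by a reflection in $Q$ if there is one. Write
$$qy=\epsilon(q)y+\chi(u(q)),$$
where $\epsilon(q)=\pm1$, $u(q)\in\mathbb Z^r$, and $\chi$ identifies $\mathbb Z^r$ with the group of translations. Then $r\ge2$ and $u(qq')=u(q)+\epsilon(q)u(q')$. By Lemma 5.1(c), $Q^+=\ker\epsilon$ lies in some $A^+(g)$. Almost malnormality gives $Q\le A(g)$.

Choose $a_i\in Q^+$ with $u(a_i)$ the $i$-th basis vector, and let $s:\mathbb Z^r\to Q^+$ send that vector to $a_i^\nu$. The image of $s$ is central in $Q^+$. Moreover $q\,s(w)\,q^{-1}=s(\epsilon(q)w)$, where the sign is read off from the action on $Y$.

For an integer matrix $\mu$, the formula
$$\varphi(q)=s(2\mu\,u(q))\,q$$
defines an endomorphism of $Q$. It is the identity on $Q_0$, and $u(\varphi(q))=(1+2\nu\mu)u(q)$. So it is an automorphism whenever $1+2\nu\mu\in GL_r(\mathbb Z)$. A point stabilizer is either $Q_0$ or $\langle Q_0,x\rangle$ with $\epsilon(x)=-1$. On the latter, $\varphi$ is conjugation by $s(\mu\,u(x))$.

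Euclid's algorithm gives $P_k\in GL_r(\mathbb Z)$ with $\chi\circ P_k\to0$. By the initial remark we may take $P_k\equiv1\pmod{2\nu}$. This gives (1), with $y_k=0$.

*The estimate in (2).* If some $x\in\mathrm{Stab}_Q(p)$ is not in $Q_0$, then $c_{p,k}\,p$ is the only fixed point of $\varphi_k(x)$ in $Y$. Its distance from $y_k$ is $\frac12d(y_k,\varphi_k(x)y_k)$, which tends to zero.

Otherwise $c_{p,k}$ may be multiplied by any element of the centralizer of $Q_0$ in $Q$. This is a normal subgroup of finite index. Its orbit closures form a finite partition of the connected space $Y$, so its orbits are dense. We can therefore put $c_{p,k}\,p$ as close to $y_k$ as we wish. ∎

### A shortening move

Fix a splitting of $L$ over finite groups, with vertex groups $V_j$ generated by the images of finite sets $\Sigma_j\subset F$. Put $\|\rho\|=\sum_j|\rho|_{\Sigma_j}$ and
$$\mathcal U_\alpha=\{\rho\in\Omega:\ \|\rho\hat\alpha^m\|\le\|\rho\|-1\text{ for some }m\ge1\}.$$

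**Proposition 5.3.** *Suppose $V=V_1$ is not bounded, and has no non-trivial splitting over a subgroup of order at most $C$ relative to some finite set of bounded subgroups. Then there is a modular $\alpha$ with $\mathcal U_\alpha\in\omega$ that is a conjugation on every bounded subgroup of every $V_j$.*

*Proof.* Use the notation above, with $\Sigma=\Sigma_1$. We first construct an automorphism of $V$.

*Case 1: some component $Y$ is not simplicial.* Work in the graph of groups of the skeleton. For an oriented edge $e$, let $p_e$ be its attaching point in the vertex tree at its origin. Write $s\in\Sigma$ as a reduced loop $g_0e_1g_1\cdots e_ng_n$, based at a component containing $o$. Then
$$d(o,so)=d(o,g_0p_{e_1})+\sum_{0<i<n}d(p_{\bar e_i},g_ip_{e_{i+1}})+d(p_{\bar e_n},g_no),\tag{3}$$
with a single term if $n=0$. By minimality, each arc of $T$ is covered by finitely many translates of the segments $[o,so]$. So for some $s$, a term of (3) measured in $Y$ is positive.

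Take the natural extension $\alpha_k$ of $\varphi_k$, with $c_e=c_{p_e,k}$. If the base component is $Y$, replace $o$ by $y_k$. For $\alpha_k(s)$, each middle term measured in $Y$ becomes
$$d\big(c_{\bar e_i}p_{\bar e_i},\ \varphi_k(g_i)\,c_{e_{i+1}}p_{e_{i+1}}\big).$$
This tends to zero by Lemma 5.2, as do the end terms measured in $Y$. All other terms are unchanged. For large $k$, the elements $\alpha_k(s)$ therefore move the new base point by a total distance less than 1. Fix such an $\alpha=\alpha_k$.

Collapse the edges of the skeleton that are not incident to a translate of $Y$. By Lemma 5.2, the resulting $V$-tree satisfies (M1) and (M2). Also, $\alpha$ is a conjugation on every subgroup elliptic in $T$. Indeed, such a subgroup either fixes a vertex of the skeleton outside the orbit of $Y$, or is conjugate into a point stabilizer of $Q$.

*Case 2: all components are simplicial.* The skeleton is cocompact, so $T$ is simplicial. Subdivide so that $o$ is a vertex and there are no inversions. Choose an edge $e=[a,b]$. It gives a non-trivial splitting of $V$ relative to the bounded subgroups, so its stabilizer $V_e$ has more than $C$ elements. By Lemma 5.1(a), $V_e$ has a central loxodromic element $c$. Take $m_\rho$ and $z$ from Lemma 5.1(d). Inverting $c$ if necessary, we have $m_\rho\ge1$ a.e.

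Let $T_a$ and $T_b$ be the components containing $a$ and $b$ after the open edges in the orbit of $e$ are removed. Let $W_a,W_b$ be their stabilizers. Then either $V=W_a*_{V_e}W_b$, or $V$ is an HNN extension of $W_a$ with stable letter $t$ and $T_b=tT_a$. Let $\alpha$ be the Dehn twist that is the identity on $W_a$ and, respectively, conjugates $W_b$ by $c$ or sends $t$ to $ct$. The one-edge splitting satisfies (M1) and (M2), and $\alpha$ is a conjugation on every subgroup elliptic in $T$.

Since $z$ centralizes $V_e$, the same formulas with $z$ in place of $c$ define an action $\psi$ of $V$ on $\mathcal T$. Define a $\psi$-equivariant map $f:T\to\mathcal T$ to be the inclusion on $T_a$, the map $z$ on $T_b$, and linear from $e$ onto $[a,zb]$. It is 1-Lipschitz and strictly contracts the edges in the orbit of $e$. Hence
$$\sum_{s\in\Sigma}d\big(f(o),\psi(s)f(o)\big)<1.$$

Finitely many identities in $L$ express the elements of $\Sigma$ in terms of the splitting, and describe $\alpha$ on the letters involved and on $c$. Once $\alpha$ is extended to $L$ as below, Proposition 4.1 gives an $\hat\alpha$-invariant approximation in which these identities hold. Almost every $\rho$ factors through it. So $\psi(s)=(\rho\hat\alpha^{m_\rho}(s))$ for $s\in\Sigma$.

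*Conclusion.* In both cases $\alpha$ is a conjugation on the finite subgroups of $V$, so it has a natural extension to $L$. Blowing up the vertex $V$ shows that this extension is modular. It is a conjugation on the bounded subgroups of $V$, and on each $V_j$ with $j\ne1$.

The latter conjugations hold in a deep invariant approximation. So for a.e. $\rho$ we have $|\rho\hat\alpha^m|_{\Sigma_j}=|\rho|_{\Sigma_j}$ for all $m$ and all $j\neq1$. Taking $m_\rho=1$ in Case 1, we have also shown that
$$\lim_\omega|\rho\hat\alpha^{m_\rho}|_\Sigma/\lambda_\rho<1.$$
Since $\lambda_\rho\to\infty$, it follows that $\mathcal U_\alpha\in\omega$. ∎

## 6. Proofs of Theorems B and C

For $\eta,\omega\in\beta\Omega$, write $\eta\le\omega$ if the following hold.

- **(O1)** $N_\omega\subset N_\eta$.
- **(O2)** Every element of $F$ that is loxodromic for $\eta$ is loxodromic for $\omega$.
- **(O3)** Whenever $|\omega|_\Sigma<\infty$, we have $|\eta|_\Sigma=|\omega|_\Sigma$ and $\langle\Sigma\rangle\cap N_\eta=\langle\Sigma\rangle\cap N_\omega$.

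This relation is transitive, and $\{\eta:\eta\le\omega\}$ is closed in $\beta\Omega$. Write $\eta<\omega$ if $\eta\le\omega$ and $N_\eta\ne N_\omega$. Call $\omega$ *terminal* if $L_\omega$ has a splitting, possibly trivial, with finite edge groups and bounded vertex groups.

**Proposition 6.1.** *For each $\omega$ there are a finite set $\mathfrak S$ of modular automorphisms of $L_\omega$, closed under inverses, and a map $\rho\mapsto\rho'=\rho w_\rho$ of $\Omega$, where each $w_\rho$ is a product of lifts of elements of $\mathfrak S$, with the following properties. Let $\omega'$ be the image of $\omega$ under this map.*

1. *Let $U\le F$ be f.g., and suppose every $\alpha\in\mathfrak S$ is a conjugation on the image of $U$. Then $\rho'|_U$ is conjugate to $\rho|_U$ for $\omega$-a.e. $\rho$.*
2. *$\omega'\le\omega$.*
3. *Either $\omega'<\omega$, or $\omega'$ is terminal.*

*Proof.* Apply Lemma 3.1 to $L=L_\omega$, the constant $C$ of Lemma 5.1, and the family of $\omega$-bounded subgroups. Use the resulting splitting to define $\|\cdot\|$. The set
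$$\mathcal Z=\{\eta\le\omega:\ N_\eta=N_\omega,\ \lim\nolimits_\eta\|\rho\|=\infty\}$$
is closed, hence compact.

Let $\eta\in\mathcal Z$. Some vertex group is not $\eta$-bounded, and all $\omega$-bounded subgroups are $\eta$-bounded. So Proposition 5.3 gives an automorphism $\alpha$ with $\mathcal U_\alpha\in\eta$. Every $\omega$-bounded subgroup is conjugate into a vertex group, so $\alpha$ is a conjugation on it. By (O2) and formula (1), $\mathcal A_\eta\subset\mathcal A_\omega$. Hence $\alpha$ is modular for $\omega$.

The condition $\mathcal U_\alpha\in\eta$ is open in $\eta$, so finitely many such $\alpha$ suffice for all of $\mathcal Z$. Let $\mathfrak S$ consist of these and their inverses. In the monoid generated by their lifts, choose $w_\rho$ with
$$\|\rho w_\rho\|<\inf_w\|\rho w\|+1 .$$
No $\rho'$ lies in any $\mathcal U_\alpha$ with $\alpha\in\mathfrak S$. Therefore $\omega'\notin\mathcal Z$.

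For (1), use Proposition 4.1 to choose an invariant approximation so deep that each $\hat\alpha$ is a conjugation on the image of $U$ in it. Every product of the $\hat\alpha$ is then also a conjugation on that image. Almost every $\rho$ factors through the approximation, and (1) follows.

For (2), let $r\in N_\omega$, and choose an invariant approximation $F/N'$ with $r\in N'$. If $\rho$ kills $N'$, so does $\rho'$. This gives (O1). Conditions (O2) and (O3) follow from (1) applied to bounded subgroups, since non-loxodromic elements generate bounded subgroups.

Finally, suppose $N_{\omega'}=N_\omega$. Since $\omega'\notin\mathcal Z$, all the vertex groups are $\omega'$-bounded. This proves (3). ∎

Fix such data for every $\omega$. Call $\omega$ *resolved* if the sequence $\omega,\omega',\omega'',\dots$ contains a terminal ultrafilter.

A group $U$ is *f.p. relative to* subgroups $K_1,\dots,K_p$ if the inclusions extend to an epimorphism $F_0*K_1*\dots*K_p\to U$, with $F_0$ free of finite rank, whose kernel is finitely normally generated. Call a f.g. subgroup of $L_\omega$ *good* if it is f.p. relative to finitely many bounded subgroups. A subgroup that splits with good vertex groups and f.g. edge groups is good.

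**Lemma 6.2.** *If $\omega$ is resolved, then all members of $\mathcal A_\omega$ are f.g. and all f.g. subgroups of $L_\omega$ are good.*

*Proof.* First let $\omega$ be terminal. Every f.g. subgroup inherits a splitting with finite edge groups and bounded vertex groups, so it is good.

Let $g$ be loxodromic. If $g$ is hyperbolic on the Bass–Serre tree, then $A(g)$ acts on its axis with finite kernel, and is virtually cyclic. Otherwise $g^\nu$ fixes a unique vertex, so $A(g)$ lies in a bounded subgroup. The $\omega$-limit of the signed stable translation length is then a homomorphism $A^+(g)\to\mathbb R$. By (F1), its kernel is the finite torsion subgroup and its image is discrete. So $A(g)$ is again virtually cyclic.

By induction, it remains to deduce the conclusions for $\omega$ from those for $\omega'$.

Suppose $B\in\mathcal A_\omega$ is not f.g. By Lemma 4.2(3), all elements of $\mathfrak S$ are conjugations on one large subgroup $B_0$, which we may take to be abelian. By Proposition 6.1(1), $B_0$ embeds in $L_{\omega'}$, and its elements of infinite order remain loxodromic. So $B_0$ embeds in a member of $\mathcal A_{\omega'}$. It is therefore f.g., a contradiction.

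Consequently, all subgroups of edge stabilizers of the trees $S_\alpha$, $\alpha\in\mathfrak S$, are f.g. Split a given f.g. subgroup using the first of these trees. Split the resulting vertex groups using the second, and so on. All groups that arise are f.g., so it suffices to treat a f.g. subgroup $U$ that is elliptic in every $S_\alpha$.

If $U$ lies in a stabilizer of type (b) or (c), it is f.p. Otherwise every $\alpha\in\mathfrak S$ is a conjugation on $U$. By Proposition 6.1(1), $U$ then embeds in $L_{\omega'}$, with the same bounded subgroups for $\omega$ and $\omega'$. Hence $U$ is good. ∎

**Proposition 6.3.** *Every ultrafilter is resolved.*

*Proof.* Suppose the set $\mathcal D$ of unresolved ultrafilters is non-empty. For $\omega\in\mathcal D$ we have $\omega'\in\mathcal D$, and $\omega'<\omega$ by Proposition 6.1(3).

Enumerate $F=\{r_1,r_2,\dots\}$ and choose $\omega_0\in\mathcal D$. Inductively choose $\omega_i\in\mathcal D$ with $\omega_i<\omega_{i-1}$, and with $r_i\in N_{\omega_i}$ if that is possible. Let $\omega_\infty$ be a cluster point of the sequence. Then $\omega_\infty\le\omega_i$ for all $i$, and $N_{\omega_\infty}=\bigcup_iN_{\omega_i}$.

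Suppose $\omega_\infty\in\mathcal D$. Then $\omega_\infty'$ belongs to $\mathcal D$ and kills some $r_i\notin N_{\omega_\infty}$. But $\omega_\infty'$ was an available choice at step $i$, so $r_i\in N_{\omega_i}$. This is a contradiction, and so $\omega_\infty$ is resolved.

By Lemma 6.2, $L_{\omega_\infty}$ is good. Thus there are a finite set $\mathcal R\subset F$ and finite sets $\Sigma_1,\dots,\Sigma_p\subset F$, with $|\omega_\infty|_{\Sigma_j}<\infty$, such that $N_{\omega_\infty}$ is normally generated by $\mathcal R$ and the groups $\langle\Sigma_j\rangle\cap N_{\omega_\infty}$.

The conditions $\mathcal R\subset N_\eta$ and $|\eta|_{\Sigma_j}<\infty$ define a neighbourhood of $\omega_\infty$, so some $\omega_i$ satisfies them. By (O3),
$$\langle\Sigma_j\rangle\cap N_{\omega_i}=\langle\Sigma_j\rangle\cap N_{\omega_\infty}\quad\text{for all }j.$$
Hence $N_{\omega_i}=N_{\omega_\infty}$, contradicting $\omega_{i+1}<\omega_i$. ∎

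**Proof of Theorem C.** Combine Lemma 6.2 and Proposition 6.3. The centralizer of a loxodromic element $g$ lies in the virtually abelian group $A(g)$. ∎

**Proof of Theorem B.** Write $H$ as a quotient of $F$, and let $\Omega_H\subset\Omega$ consist of the homomorphisms that factor through $H$. Let $\omega$ contain $\Omega_H$. Put $\omega_0=\omega$ and $\omega_{i+1}=\omega_i'$, and let $\omega_m$ be terminal. Write $\mathfrak S_i$ for the set attached to $\omega_i$.

The group $H$ is an approximation of $L_{\omega_0}$. Each approximation of $L_{\omega_i}$ is also one of $L_{\omega_{i+1}}$. So we can choose successive quotients $H\to H_0\to\dots\to H_m$ as follows.

For $i<m$, let $H_i$ be an approximation of $L_{\omega_i}$ invariant under the lifts of $\mathfrak S_i$. Take it deep enough that the lifts of $\alpha$ and $\alpha^{-1}$ induce mutually inverse automorphisms. Let $M_i$ be the group generated by these automorphisms.

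Obtain $H_m$ by applying Lemma 3.2(b) to the terminal splitting of $L_{\omega_m}$. It splits over finite groups, and its vertex groups $\langle\Sigma_v\rangle$ have bounded images. So there is a constant $D$ such that $\omega_m$-a.e. $\sigma$ factors through $H_m$ and satisfies $|\sigma|_{\Sigma_v}\le D$ for all $v$.

Given $\rho=\rho_0$, define $\rho_{i+1}=\rho_i'$ using the map attached to $\omega_i$. For $\omega$-a.e. $\rho$, each $\rho_i$ factors through $H_i$ and $\rho_m$ satisfies the bound. Then $\rho_i=\rho_{i+1}\pi_{i+1}\alpha_i$ for some $\alpha_i\in M_i$. So $\rho_m$ yields $\rho$.

Thus every ultrafilter containing $\Omega_H$ contains the set of homomorphisms obtained from one resolution and one bound. By compactness, finitely many of these sets cover $\Omega_H$. Take $D$ to be the largest of their bounds. ∎

## 7. Relatively hyperbolic targets

Let $G$ be hyperbolic relative to $\mathcal P=\{P_1,\dots,P_n\}$. Let $X$ be the coned-off Cayley graph for a finite relative generating set. Its vertices are the elements of $G$ and a cone vertex for each coset $gP_i$, joined to the elements of that coset.

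The graph $X$ is hyperbolic, and the action on it is acylindrical [Os, Proposition 5.2]. So §§2–6 apply to $\mathcal G=\{(G,X)\}$. The graph is also fine [Hr, DGO]. In particular, for each $\ell$, only finitely many elements of $P_i$ can be joined to $1$ by a path of length at most $\ell$ that avoids the cone vertex $P_i$.

Fix $\omega$, and let ${}^*G$ and ${}^*P_i$ denote ultrapowers. Embed $G$ diagonally in ${}^*G$, and put $G_b=\langle G,{}^*P_1,\dots,{}^*P_n\rangle$.

**Lemma 7.1.** *The group $G_b$ is the amalgam obtained by attaching each ${}^*P_i$ to $G$ along $P_i$. Every bounded subgroup of $L_\omega$ is conjugate in ${}^*G$ to a subgroup of $G_b$.*

*Proof.* Suppose the amalgam does not inject into ${}^*G$. Then there is a relation
$$p_1g_1\cdots p_mg_m=1,\qquad m\ge1,$$
with $p_j\in{}^*P_{i_j}\setminus P_{i_j}$ and $g_j\in G$, where $g_j\notin P_{i_j}$ whenever $j<m$ and $i_j=i_{j+1}$. The coordinate $p_j(\rho)$ lies outside any given finite set a.e.

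For a.e. $\rho$, the relation gives a closed path in $X$, based at $1$, whose length does not depend on $\rho$. Each $g_j$ is represented by a translate of a fixed path. Each $p_j(\rho)$ is represented by a *special passage* of length two through a cone vertex $c_j$.

Suppose a closed subpath, based at a vertex other than $c_j$, contains the $j$-th special passage and no other special passage through $c_j$. Each visit $(a,c_j,b)$ determines an element $a^{-1}b\in P_{i_j}$. So does each excursion between cyclically consecutive visits. The cyclic product of all these elements is 1. Excursions contribute elements of a fixed finite set, by fineness. Non-special visits do too, because they come from the fixed paths. So $p_j(\rho)$ lies in a finite set independent of $\rho$. For a.e. $\rho$, therefore, no such subpath exists.

Applying this to the whole path gives $c_j=c_{j'}$ for some $j<j'$. Take $j'-j$ minimal. If $j'=j+1$, then $i_j=i_{j+1}$ and $g_j\in P_{i_j}$, which was excluded. Otherwise the subpath from $c_j$ to $c_{j'}$ has exactly one special passage through $c_{j+1}\neq c_j$. This is again a contradiction.

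For the second assertion, conjugate a.e. $\rho$ so that the generators of the bounded subgroup move the vertex $1$ by a uniformly bounded amount. Each generator is then a product of boundedly many relative generators and peripheral elements. The pattern of this product is constant a.e., so the generator lies in $G_b$. ∎

**Proof of Theorem A.** Follow the proof of Theorem B, changing only the choice of $H_m$.

By Lemma 7.1, each vertex group of the terminal splitting of $L_{\omega_m}$ acts on the Bass–Serre tree of $G_b$. Blow up the terminal splitting using cocompact subtrees for these actions. Each new vertex group is conjugate in ${}^*G$ into $G$ or into some ${}^*P_i$. Call the vertex rigid or parabolic according to its type in the Bass–Serre tree. Every edge with infinite group joins vertices of the two types.

Apply Lemma 3.2(b) to this splitting to obtain $H_m=\Lambda$. For a rigid vertex $v$, the map $\Lambda_v\to{}^*G$ is conjugate to a homomorphism $\sigma_v:\Lambda_v\to G$. For a parabolic vertex, it is conjugate into some ${}^*P_v$. These labels define a peripheral datum. Since the vertex groups are f.g., $\omega_m$-a.e. homomorphism factors through $\Lambda$ and is standard. The same compactness argument proves the first assertion.

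For the second, let $\omega$ contain the set of embeddings of $H$. Then $L_\omega=H$, and $\rho'$ is an embedding whenever $\rho$ is. So $N_{\omega'}=N_\omega$, and $\omega'$ is terminal. All sufficiently deep approximations of the f.p. group $H$ equal $H$. We thus obtain a peripheral datum on $H$ itself, together with a finite set of automorphisms of $H$. By compactness, finitely many such pairs account for all embeddings. Let $M$ be generated by all the automorphisms that occur. ∎

**Proof of Corollary D.** Let $L$ be a limit group of the sequence.

Suppose $L$ is bounded. By Lemma 7.1 it acts on the Bass–Serre tree of $G_b$, whose edge stabilizers are conjugates of the $P_i$. If $L$ fixed a vertex, then almost all $\rho_k$ would be conjugate to one homomorphism, or almost all would be parabolic. So the action is non-trivial.

Suppose $L$ is not bounded. We may assume it has no non-trivial splitting over a finite group, so §5 applies with $V=L$. There are three cases.

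- If $T$ is simplicial, use an edge of $T$ and Lemma 5.1(a).
- If $T$ has a non-simplicial component $Y\ne T$, use an edge of the skeleton incident to $Y$ and Lemma 5.2.
- If $T$ is a single axial component, then $L$ lies in a member of $\mathcal A$ and maps onto $\mathbb Z$ or the infinite dihedral group, so it splits. If $T$ is a single Seifert component, then [Gu, Corollary 5.2] gives a splitting over a cyclic extension of an arc stabilizer, and arc stabilizers are finite.

In each case the edge group is virtually cyclic or lies in a member of $\mathcal A$. By Theorem C it is f.g. and virtually abelian.

If the $\rho_k$ are injective, then $L=H$ embeds in $G$. Virtually abelian subgroups of $G$ are elementary, which gives the last assertion. ∎

## 8. Finite presentability is necessary

Jaligot and Sela [JS] leave open how to encode the homomorphisms from a f.g. group to free products. No encoding of the form given in Theorem A is possible.

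**Proposition 8.1.** *There are f.g. groups $H$ and $P$ for which the first assertion of Theorem A fails with $G=P*P$, hyperbolic relative to its two factors. It fails even if the $H_i$ may be arbitrary quotients of $H$ and $M_i=\mathrm{Aut}(H_i)$.*

*Proof.* Let $k$ range over the odd integers at least 5, and let $A_k$ be the alternating group. Let $P\le\prod_k A_k$ be generated by the two sequences $((1\,2\,3))_k$ and $((1\,2\cdots k))_k$. This is B. H. Neumann's group [Ne]. It contains $\bigoplus A_k$, with quotient $\mathrm{Alt}_{\rm fin}(\mathbb Z)\rtimes\mathbb Z$.

Put $\Delta_k=A_k*A_k\le G$. Let $H\le\prod_k\Delta_k$ be generated by the two evident copies of $P$. Then $H$ contains $\bigoplus\Delta_k$. Let $\rho_k:H\to\Delta_k\le G$ be the projections.

Suppose one resolution, with last group $\Lambda$, accounts for infinitely many $\rho_k$. For these $k$ there are standard epimorphisms $\sigma_k:\Lambda\to\Delta_k$. Their images are non-parabolic and pairwise non-isomorphic, so the splitting of $\Lambda$ is non-trivial.

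Let $U_j$ be the image of $\Delta_j\le H$ under the quotient map $H\to\Lambda$. The $U_j$ are f.g., perfect and normal, and they commute with one another.

The map $\sigma_k$ cannot kill every $U_j$. The infinite simple group $\mathrm{Alt}_{\rm fin}(\mathbb Z)$ has trivial image in the virtually free group $\Delta_k$. So $\Delta_k$ would be generated by two elements, contrary to Grushko's theorem.

Choose $j=j(k)$ with $\sigma_k(U_j)\ne1$. This normal subgroup of $\Delta_k$ contains a non-trivial torsion element. It therefore contains a factor $A_k$ and all its conjugates, and is neither finite nor parabolic. It is generated by two finite images of $A_j$ and is infinite, so it is their free product. Hence $A_k$ embeds in $A_j$, and $j(k)\ge k$.

It follows that there are $j\ne j'$ such that $U_j$ and $U_{j'}$ each have infinite non-parabolic image under some standard homomorphism. Standard homomorphisms send edge groups to finite or parabolic groups. So neither $U_j$ nor $U_{j'}$ fixes an edge of the minimal Bass–Serre tree of $\Lambda$.

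An elliptic normal subgroup would fix the whole minimal tree, so the f.g. group $U_{j'}$ contains a hyperbolic element. Its axis is preserved by $U_j$. Being perfect, $U_j$ acts trivially on this line and so fixes an edge, a contradiction. ∎
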